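\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand\bZ{\mathbb{Z}}
\newcommand\bR{\mathbb{R}}
\newcommand\bC{\mathbb{C}}
\newcommand\bF{\mathbb{F}}
\newcommand\bE{\mathbb{E}}
\newcommand\PP{\mathcal{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\EE{\mathcal{E}}
\newcommand\RR{\mathcal{R}}
\newcommand\eps{\epsilon}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\gen{gen}
\DeclareMathOperator\rep{rep}
\DeclareMathOperator\re{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

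\begin{document}

\title[Generators of finite index subgroups]{Optimal generating systems for the finite index subgroups of $\SL(n,\bZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge4$. We prove that every subgroup of index $D$ in $\SL(n,\bZ)$ is generated by matrices of norm $O(D^{1/(n-1)+\eps})$, and that each of its cosets contains such a matrix. The exponent is optimal in both statements. It is smaller than the exponent $2/n$ given by the best possible spectral gap. The main step is to exhibit cancellation in the least tempered part of the continuous spectrum, uniformly over all finite index subgroups. The subgroup enters this step through an elementary estimate on the widths of its cusps. For $n=3$ we obtain the exponent $14/27$, against the lower bound $1/2$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let us write
\[
\Gamma:=\SL(n,\bZ),\qquad \|g\|_F:=\sqrt{\tr(gg^t)}.
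\]
For a finite index subgroup $\Lambda\le\Gamma$, we let $\gen(\Lambda)$ be the least $R$ such that $\Lambda$ is generated by matrices of norm at most $R$. We let $\rep(\Lambda)$ be the least $R$ such that every coset $\Lambda\gamma$ contains a matrix of norm at most $R$. How large can these quantities be in terms of the index?

For $n=2$, the search for explicit generators goes back to Rademacher~\cite{Rademacher}, and Kulkarni~\cite{Kulkarni} approached it through special polygons. Doan, Kim, Lang and Tan~\cite{DKLT} proved that if $N$ is a prime or the square of a prime, then $\Gamma_0(N)$ has independent generators of norm less than $2N-1$. This bound is linear in the index. Steiner~\cite{Steiner} obtained generators of norm $O(N^{1+\eps})$ for all $N$. Both proofs use the particular shape of $\Gamma_0(N)$. For a general subgroup of the modular group, the denominators in a special polygon can be exponential in the index~\cite[Example 2.4]{DKLT}.

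In higher rank there are no free product decompositions, but the question of size remains. Our main theorem gives the counterpart of the linear bound for \emph{every} subgroup of finite index.

\begin{thm}\label{t:main}
Let $n\ge4$ and $\eps>0$. There is a constant $C=C(n,\eps)$ such that every subgroup $\Lambda$ of index $D$ in $\SL(n,\bZ)$ satisfies
\[
\gen(\Lambda)\le CD^{\frac1{n-1}+\eps}
\qquad\text{and}\qquad
\rep(\Lambda)\le CD^{\frac1{n-1}+\eps}.
\]
Furthermore, $O_n(\log 2D)$ generators of this size suffice.
\end{thm}

Thus, whenever $\SL(n,\bZ)$ acts transitively on $D$ points, any point can be sent to any other by a matrix of norm $O(D^{1/(n-1)+\eps})$. The exponent cannot be lowered.

\begin{thm}\label{t:optimal}
Let $n\ge4$. As $D\to\infty$, we have
\[
\max_{[\Gamma:\Lambda]\le D}\gen(\Lambda)=D^{\frac1{n-1}+o(1)}
\qquad\text{and}\qquad
\max_{[\Gamma:\Lambda]\le D}\rep(\Lambda)=D^{\frac1{n-1}+o(1)}.
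\]
\end{thm}

\begin{rem}\label{r:three}
For $n=3$ we fall slightly short. We prove Theorem~\ref{t:main} with the exponent $14/27$, whereas the lower bound has the exponent $1/2$. The loss comes only from the bound $5/14$ towards the Ramanujan conjecture for $\GL(3)$; the bound $1/3$ would remove it. We make no claim for $n=2$.
\end{rem}

For $n\ge3$, every finite index subgroup contains a principal congruence subgroup $\Gamma(N)$; see~\cite{BMS}. Sury and Venkataramana~\cite{SV} gave explicit generators of $\Gamma(N)$. Kamber and Varj\'u~\cite{KV} showed that every element of $\SL(n,\bZ/N\bZ)$ has a lift of norm $O(N^2\log N)$. Together with Lemma~\ref{l:level} below, these results give the exponent $2/(n-1)$ in Theorem~\ref{t:main}. The spectral method of lattice point counting~\cite{DRS,GN}, run with the best possible spectral gap, gives $2/n$; see Remark~\ref{r:gap}. Much smaller representatives exist for \emph{almost all} cosets in particular families~\cite{KL,AB,ABN}, but such results do not control every coset.

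The obstruction to improving $2/n$ is a family of degenerate Eisenstein series. They occur for every $\Lambda$, so no progress on the Ramanujan conjecture can remove them. These series also receive separate treatment in the work of Blomer and Lutsko~\cite{BL} on counting in $\SL(n,\bZ)$ itself. We need to estimate their contribution for an arbitrary $\Lambda$, losing no power of the level.

Our first observation is that, for a subgroup of level $N$, almost all short integer vectors represent cusps of width close to $N$ (Lemma~\ref{l:defect}). The proof uses only commuting transvections, and it replaces any classification of the subgroups of $\SL(n,\bZ/N\bZ)$.

The second observation is that we may count with weights of both signs. A weighted difference of two spheres cancels a pole and lets us move the line of integration of the Eisenstein series almost to the edge of the critical strip. After a dyadic decomposition, what remains is a congruence between short vectors. The divisor bound handles the narrow cusps, and the size of the orbits handles the wide ones. This gives an asymptotic formula for every coset (Theorem~\ref{t:count}). To find generators, we apply the formula both to $\Lambda$ and to the subgroup generated by its small elements, and we compare the main terms.

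\section{Preliminaries}\label{s:prelim}

Throughout, $n\ge3$ and $\Lambda\le\Gamma$ has finite index $D\ge2$. Its \emph{level} is the least $N\ge2$ such that $\Gamma(N)\le\Lambda$. Implied constants depend only on $n$ and $\eps$. Vectors are rows unless stated otherwise, and $|\cdot|$ is the Euclidean norm.

\subsection{Cusps and their widths}\label{ss:width}

\begin{lem}\label{l:principal}
The group $\Gamma(N)$ is generated by $O(1)$ matrices of norm $O(N)$.
\end{lem}

\begin{proof}
Let $E_{ij}$ denote the matrix units. The matrices $I+NE_{ij}$ with $i\ne j$ generate a group containing $\Gamma(N^2)$; see~\cite{Tits,BMS}. The map $Y\mapsto I+NY$ identifies the trace zero matrices modulo $N$ with $\Gamma(N)/\Gamma(N^2)$. The trace zero matrices are spanned by the matrices $E_{ij}$ and $E_{ii}-E_{jj}+E_{ij}-E_{ji}$ with $i\ne j$. Each such $Y$ has square zero, so that $I+NY\in\Gamma(N)$.
\end{proof}

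Let $H$ be the image of $\Lambda$ in $\bar\Gamma:=\SL(n,\bZ/N\bZ)$. The group $\bar\Gamma$ acts transitively on the set $\PP$ of primitive vectors modulo $N$. We put $J:=\#\PP$, so that $N^n/2\le J\le N^n$. Denoting stabilizers by subscripts, we define for $u\in\PP$
\begin{equation}\label{e:w}
w(u):=[\bar\Gamma_u:H_u]=\frac{D\cdot\#(uH)}{J}.
\end{equation}
The transvections
\[
U_u:=\{I+\eta u\mid \eta\text{ is a column with }u\eta=0\}\cong(\bZ/N\bZ)^{n-1}
\]
form a normal subgroup of $\bar\Gamma_u$. The action of $\bar\Gamma_u$ on $U_u$ by conjugation has image $\SL(n-1,\bZ/N\bZ)$.

\begin{defn}
The \emph{width} $m(u)$ is the exponent of $U_u/(U_u\cap H)$, and the \emph{defect} is $\delta(u):=N/m(u)$. For a nonzero $u\in\bZ^n$, we define $w(u)$, $m(u)$ and $\delta(u)$ by first dividing $u$ by the greatest common divisor of its entries.
\end{defn}

\begin{exmp}
Let $N=p$ be prime, and let $H$ be the stabilizer of a line or of a hyperplane in $\bF_p^n$. The width is $1$ on that subspace and $p$ outside it.
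\end{exmp}

The next proof is the familiar argument for bounding degrees of representations from below; compare~\cite{LS}.

\begin{lem}\label{l:width}
For all $u\in\PP$, we have $w(u)\ge m(u)^{n-1}/2$.
\end{lem}

\begin{proof}
Put $m:=m(u)$. The permutation representation of $\bar\Gamma_u$ on the cosets of $H_u$ has dimension $w(u)$. Its restriction to $U_u$ contains every character of $U_u/(U_u\cap H)$, and hence one of order $m$. The group $\SL(n-1,\bZ/N\bZ)$ permutes the characters of order $m$ transitively, so all of them occur. Their number is $m^{n-1}\prod_{p\mid m}(1-p^{1-n})\ge m^{n-1}/2$.
\end{proof}

\begin{lem}\label{l:level}
The following hold.
\begin{enumerate}
\item We have $D\ge N^{n-1}/2$.
\item There is a primitive $y\in\bZ^n$ such that $|y|\ll1$ and $m(y)\ge N^{1-\eps}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p$ be a prime divisor of $N$. We call $u\in\PP$ \emph{bad at $p$} if $p\mid\delta(u)$. This means that $I+(N/p)\eta u\in H$ whenever $u\eta=0$. We claim that some homogeneous polynomial $P_p$ of degree one or two vanishes modulo $p$ on all the bad vectors, but not on all of $\bF_p^n$.

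By the minimality of $N$, the group $H$ does not contain the kernel of reduction modulo $N/p$. If $p^2\nmid N$, this kernel is $\SL(n,\bF_p)$. A basis of bad vectors would put all the elementary matrices for that basis in $H$. So the bad vectors lie in a hyperplane.

If $p^2\mid N$, the kernel is the space of trace zero matrices $Y$ over $\bF_p$. Its intersection with $H$ satisfies $\tr(\Xi Y)=0$ for some non-scalar matrix $\Xi$. A bad vector $u$ then satisfies $u\Xi\eta=0$ whenever $u\eta=0$, so it is an eigenvector of $\Xi$. Some vector is not an eigenvector, and we take for $P_p$ a suitable $2\times2$ minor of the pair $u,u\Xi$. This proves the claim.

By the Chinese remainder theorem, some $u\in\PP$ is bad at no prime. Then $m(u)=N$, and $D\ge w(u)\ge N^{n-1}/2$.

For (2), fix an integer $T\ge2/\eps$, and let $L$ be the product of the primes up to $T$. Choose $y_0\in\{1,\dots,L\}^n$ with $P_p(y_0)\ne0$ for all $p\mid N$ with $p\le T$. Pick $y_1$ uniformly from $y_0+L\{1,\dots,T\}^n$. For $p>T$, the Schwartz--Zippel lemma shows that $P_p(y_1)=0$ with probability at most $2/T$. Hence some $y_1$ satisfies
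\[
\sum_{p^a\,\|\,N,\ P_p(y_1)=0}a\log p\le\eps\log N.
\]
Since the polynomials $P_p$ are homogeneous, the primitive part $y$ of $y_1$ has $\delta(y)\le N^\eps$.
\end{proof}

\subsection{The spectral decomposition}\label{ss:spectral}

Let $G:=\SL(n,\bR)$ and $K:=\SO(n)$. We normalize the Haar measure so that $\Lambda\backslash G$ has volume $D$. For a compactly supported bi-$K$-invariant function or signed measure $f$, we set
\[
R(f)\phi(g):=\int_G\phi(gx)\,f(dx),\qquad
\hat f(s):=\int_G|e_1x|^{-s}f(dx).
\]
If $f$ is smooth, then $\hat f$ is entire and decays rapidly in vertical strips. For $Y\ge1$, let $\sigma_Y$ be the bi-$K$-invariant probability measure on
\[
K\operatorname{diag}(Y,\dots,Y,Y^{1-n})K.
\]

For $r\in\PP$ and for an $H$--orbit $\OO\subseteq\PP$, we have the Eisenstein series
\[
E_r(g,s):=\sum_{\substack{u\in\bZ^n\text{ primitive}\\ u\equiv r\ (N)}}|ug|^{-s},
\qquad E_\OO:=\sum_{r\in\OO}E_r,
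\]
continued meromorphically from $\re s>n$. They satisfy $E_r(\gamma,s)=E_{r\gamma}(I,s)$ for $\gamma\in\Gamma$, and $R(f)E_\OO=\hat f(s)E_\OO$. We write $w(\OO)$ for the value of $w$ on $\OO$, and put
\[
\alpha:=\begin{cases}n-1,&\text{if }n\ge4,\\ 27/14,&\text{if }n=3.\end{cases}
\]
The following proposition collects the known results on automorphic forms that we use.

\begin{prop}\label{p:spectral}
There is an orthogonal decomposition $L^2(\Lambda\backslash G/K)=\bC\oplus\EE\oplus\RR$, preserved by the operators $R(f)$, with the following properties.
\begin{enumerate}
\item For smooth compactly supported $\phi$ and $\phi'$, the inner product of their projections to $\EE$ is
\[
c_n\sum_\OO\frac1{w(\OO)}\int_{\re s=n/2}
\langle\phi,E_\OO(\cdot,s)\rangle\,
\overline{\langle\phi',E_\OO(\cdot,s)\rangle}\,|ds|,
\]
where $c_n>0$ depends only on $n$.
\item The norm of $R(\sigma_Y)$ on $\RR$ is $O(Y^{-\alpha+\eps})$.
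\end{enumerate}
\end{prop}

\begin{proof}
By Langlands~\cite{Langlands} and M\oe glin--Waldspurger~\cite{MW}, the spectrum is indexed by expressions $n=\sum_i d_im_i$ together with unitary cuspidal representations $\pi_i$ of $\GL(d_i)$. The block $(d_i,m_i)$ contributes archimedean parameters whose real parts have absolute value at most $(m_i-1)/2+\theta_{d_i}$. Here $\theta_d$ is a bound towards the Ramanujan conjecture for $\GL(d)$. We may take $\theta_1=0$, $\theta_2=7/64$ and $\theta_3=5/14$ by~\cite{KS}, and $\theta_d=1/2$ in general~\cite{LRS}.

The single block $(1,n)$ gives the constants. We let $\EE$ correspond to the pair of blocks $(1,n-1),(1,1)$. It consists of the Eisenstein series induced from the constant functions on the stabilizers of rational lines $\ell$. In the Plancherel formula, the $\Lambda$--orbit of $\ell$ is weighted by the reciprocal of the covolume of its stabilizer. This covolume is a fixed multiple of $[\Gamma_\ell:\Lambda_\ell]$. The $\Lambda$--orbits of primitive vectors correspond to the orbits $\OO$. Passing from lines to vectors multiplies each term by $4$, whether or not $\OO=-\OO$. This gives (1).

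Let $\RR$ be the remaining part, and let $\theta$ be the supremum of the absolute values of the real parts of its parameters. A remaining block has either $d_i=1$ and $m_i\le n-2$, or $d_i\ge2$ and $m_i\le\lfloor n/2\rfloor$. Therefore
\[
\theta\le\frac{n-3}2\quad(n\ge5),\qquad
\theta\le\frac12+\frac7{64}\quad(n=4),\qquad
\theta\le\frac5{14}\quad(n=3).
\]
Harish-Chandra's bound for spherical functions~\cite[Proposition 7.15]{Knapp} shows that the norm in (2) is $O(Y^{n\theta-n(n-1)/2+\eps})$. In each case $n(n-1)/2-n\theta\ge\alpha$.
\end{proof}

\section{Bounds on the norms of generators}\label{s:bound}

We will deduce Theorem~\ref{t:main} from the following weighted count. Note that neither the weight nor the error term depends on the subgroup.

\begin{thm}\label{t:count}
For each $X\ge2$, there is a real function $f_X\in C_c^\infty(G)$, supported on matrices of norm $O(X)$, with the following property. If $\Lambda$ has index $D\ge2$ and level $N\le X$, then for all $\gamma_0\in\Gamma$ we have
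\[
\sum_{\gamma\in\Lambda\gamma_0}f_X(\gamma)=\frac1D+O(X^{-\alpha+\eps}).
\]
\end{thm}

The first two subsections contain the arithmetic estimates, and the third completes the proof. \emph{In this section we write $\bE$ for the average over $\gamma\in H\gamma_0$, and we set}
\[
k:=D/N^{n-1}\ge1/2,\qquad \omega(x):=(1+|x|)^{-3n}.
\]

\subsection{Counting narrow cusps}\label{ss:narrow}

\begin{lem}\label{l:defect}
For $d\mid N$ and $A\ge1$, we have
\[
\#\{u\in\bZ^n\mid 0<|u|\le A\text{ and }d\mid\delta(u)\}\ll N^\eps(A^{n-1}+A^n/d).
\]
Consequently,
\begin{equation}\label{e:defect}
\sum_{0<|u|\le A}\min\left(1,\frac{\delta(u)}A\right)\ll N^\eps A^{n-1}.
\end{equation}
\end{lem}

\begin{proof}
Since $n\ge3$, it suffices to count primitive vectors and then sum over their multiples. After conjugating $\Lambda$ by a matrix of bounded norm, we may assume by Lemma~\ref{l:level} that $N_0:=m(e_1)\ge N^{1-\eps}$. Some character of $U_{e_1}$ of order $N_0$ is trivial on $U_{e_1}\cap H$. In other words, there is a vector $z=(z_2,\dots,z_n)$, primitive modulo $N_0$, such that
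\begin{equation}\label{e:char}
I+\eta e_1\in U_{e_1}\cap H\quad\Longrightarrow\quad N_0\mid z_2\eta_2+\dots+z_n\eta_n.
\end{equation}

Fix $u'=(u_2,\dots,u_n)$, and suppose that $u=(t,u')$ and $\tilde u=(\tilde t,u')$ are both counted. For $2\le i<j\le n$, let $\eta$ be the column with $\eta_i=u_j$, $\eta_j=-u_i$ and all other entries zero. Then $u\eta=\tilde u\eta=0$, so $H$ contains
\[
\left(I+\frac Nd\eta u\right)\left(I-\frac Nd\eta\tilde u\right)=I+\frac Nd(t-\tilde t)\eta e_1.
\]
Put $d_0:=N_0/\gcd(N_0,N/d)\ge dN^{-\eps}$. Let $c(u')$ be the greatest common divisor of $d_0$ and all the minors $z_iu_j-z_ju_i$. By~\eqref{e:char}, we have $d_0\mid(t-\tilde t)c(u')$. Thus there are $O(1+Ac(u')/d_0)$ choices for $t$.

For $c\mid d_0$, the vectors $u'$ with $c\mid c(u')$ form a lattice of index $c^{n-2}\ge c$ in $\bZ^{n-1}$. This lattice has $O(A^{n-2}+A^{n-1}/c)$ points of norm at most $A$. The total count is therefore
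\[
\ll A^{n-1}+\sum_{c\mid d_0}\frac{Ac}{d_0}\left(A^{n-2}+\frac{A^{n-1}}c\right)
\ll N^{2\eps}\left(A^{n-1}+\frac{A^n}d\right).
\]
Multiplying by $\min(1,d/A)$ and summing over $d\mid N$, we obtain~\eqref{e:defect}.
\end{proof}

\begin{lem}\label{l:congruence}
Let $M\mid N$, and let $\lambda$ be a unit modulo $M$. If $A,B,Q\ge1$ and $AB\le M$, then
\[
\bE\sum_{\substack{q\le Q\\ (q,M)=1}}\
\sum_{\substack{u,v\in\bZ^n\setminus\{0\}\\ \lambda u\gamma\equiv qv\ (M)}}
\omega\left(\frac uA\right)\omega\left(\frac vB\right)
\ll (NQ)^\eps\left(A^n+\frac{kA^{n-1}BQ}M\right).
\]
\end{lem}

\begin{proof}
We first count the solutions with $|u|\le A_1:=aA$ and $|v|\le B_1:=bB$, where $a,b\ge1$. Fix $u$, and let $S(u)$ be the average over $\gamma$ of the number of pairs $(q,v)$. We bound $S(u)$ in two ways.

For each $\gamma$, some coordinate $qv_i$ is a nonzero integer of size at most $QB_1$ in a prescribed class modulo $M$. Given this integer, there are $O((QB_1)^\eps)$ choices for $q$, and then $v$ is determined modulo $M$. Hence
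\begin{equation}\label{e:first}
S(u)\ll(QB_1)^\eps\left(1+\frac{QB_1}M\right)\left(1+\frac{B_1}M\right)^{n-1}.
\end{equation}

Next, write $u=hu_0$ with $u_0$ primitive, and put $c:=\gcd(h,M)$. Every solution has $c\mid v$, so at most $O(Q(B_1/c)^n)$ pairs $(q,v)$ can occur. For each pair, the congruence $\lambda hz\equiv qv\pmod M$ holds for a proportion at most $(c/M)^n$ of all the vectors $z$ modulo $N$. By~\eqref{e:w}, the vector $u_0\gamma$ is uniformly distributed on a set of density $\gg w(u)/D$. Lemma~\ref{l:width} now gives
\begin{equation}\label{e:second}
S(u)\ll\frac D{w(u)}\,Q\left(\frac{B_1}M\right)^n
\ll\frac{kQB_1}M\left(\frac{\delta(u)}{A_1}\right)^{n-1}\left(\frac{A_1B_1}M\right)^{n-1}.
\end{equation}

We use~\eqref{e:second} if $\delta(u)\le A_1$, and~\eqref{e:first} otherwise. Since $A_1B_1\le abM$, we find
\[
S(u)\ll(QB_1)^\eps(ab)^{n-1}\left(1+\frac{kQB_1}M\min\left(1,\frac{\delta(u)}{A_1}\right)\right).
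\]
By~\eqref{e:defect}, the sum over $u$ is at most $(ab)^{2n}$ times the bound in the lemma. It remains to multiply by $(ab)^{-3n}$ and to sum over $a,b\in\{1,2,4,\dots\}$.
\end{proof}

\subsection{Correlations of Epstein zeta functions}\label{ss:epstein}

For $M\ge2$ and a nonzero vector $r$ modulo $M$, we let
\[
\zeta_M(r,s):=\sum_{u\equiv r\ (M)}|u|^{-s}.
\]
By a \emph{scale} we mean either $M$, or one of the numbers $1,2,4,\dots$ that is less than $M$. In this subsection we assume that $\eps\le\re s\le n-\eps$, and we let $\ll_s$ allow a factor $(1+|s|)^{O(1)}$.

\begin{lem}\label{l:dyadic}
There are functions $F_A(r,s)$ on $(\bZ/M\bZ)^n$, indexed by the scales and holomorphic in $s$, such that for $r\ne0$ we have
\[
\zeta_M(r,s)=\sum_AA^{-s}F_A(r,s)
\]
and
\begin{equation}\label{e:physical}
F_A(r,s)\ll_s(A/M)^n+\sum_{u\equiv r\ (M)}\omega(u/A).
\end{equation}
Moreover, for $A>1$ and for all $r$ we have
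\begin{equation}\label{e:fourier}
F_A(r,s)=(A/M)^n\sum_{\xi\in\bZ^n\setminus\{0\}}c_A(\xi,s)e^{2\pi i\,r\cdot\xi/M},
\qquad c_A(\xi,s)\ll_s\omega(A\xi/M).
\end{equation}
\end{lem}

\begin{proof}
Fix $\psi\in C_c^\infty(1/2,2)$ with $\sum_{j\ge0}\psi(x/2^j)=1$ for $x\ge1$. Put $\phi_s(x):=|x|^{-s}\psi(|x|)$, and let $\tilde\phi_s$ be its Fourier transform on $\bR^n$. For $A=2^j$, Poisson summation gives
\[
\Phi_A(r):=\sum_{u\equiv r\ (M)}\phi_s(u/A)-(A/M)^n\tilde\phi_s(0)
=(A/M)^n\sum_{\xi\ne0}\tilde\phi_s(A\xi/M)e^{2\pi i\,r\cdot\xi/M}.
\]
For $\re s>n$, and then by analytic continuation, we have
\[
\zeta_M(r,s)=\sum_{j\ge0}2^{-js}\Phi_{2^j}(r)+\frac{\tilde\phi_s(0)}{M^n(1-2^{n-s})}.
\]
We let $F_1$ be the sum of $\Phi_1$ and the last term. We set $F_A:=\Phi_A$ for $1<A<M$, and $F_M:=\sum_{2^j\ge M}(M/2^j)^s\Phi_{2^j}$. The bounds follow from the compact support of $\phi_s$ and the rapid decay of $\tilde\phi_s$.
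\end{proof}

For $M\mid N$, scales $A,B$ and a unit $\lambda$ modulo $M$, we define
\[
T_{A,B}(\lambda,s):=\bE\sum_{r\not\equiv0\ (M)}F_A(r,s)\,F_B(\lambda r\gamma,n-s).
\]
We write $\bar q$ for the inverse of $q$ modulo the relevant modulus.

\begin{lem}\label{l:correlation}
For all scales $A,B$, all units $\lambda$ and all $Q\ge1$, we have
\[
\sum_{\substack{q\le Q\\ (q,M)=1}}|T_{A,B}(\lambda\bar q,s)|
\ll_s(NQ)^\eps\left(A^n+\frac{kA^{n-1}BQ}M\right).
\]
\end{lem}

\begin{proof}
Suppose first that $AB\le M$, and apply~\eqref{e:physical} to both factors. The product of the two sums is estimated by Lemma~\ref{l:congruence}. The other three products contribute $\ll_s Q(AB/M)^n\le QAB/M$, which is acceptable.

Suppose now that $AB>M$, so that $A,B>1$. By~\eqref{e:fourier}, each factor is $\ll_s1$ at $r=0$. We may therefore include $r=0$ at a total cost of $\ll_s Q\le QAB/M$. By orthogonality, the complete sum over $r$ is
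\[
\ll_s\left(\frac{AB}M\right)^n
\sum_{\substack{\xi,\xi'\ne0\\ -\lambda\xi'\gamma^t\equiv q\xi\ (M)}}
\omega\left(\frac{B\xi'}M\right)\omega\left(\frac{A\xi}M\right).
\]
The matrices $\gamma^t$ form a right coset of a conjugate of $H^t$. This conjugate has the same index and level as $H$. We may thus apply Lemma~\ref{l:congruence} with $(M/B,M/A)$ in place of $(A,B)$. The result is
\[
(NQ)^\eps\left(\frac{AB}M\right)^n
\left(\left(\frac MB\right)^n+k\left(\frac MB\right)^{n-1}\frac QA\right),
\]
which equals the required bound.
\end{proof}

\subsection{Establishing the upper bound}\label{ss:upper}

\begin{proof}[Proof of Theorem~\ref{t:count}]
Fix a bi-$K$-invariant function $\kappa\in C_c^\infty(G)$ which is nonnegative, invariant under inversion and of integral one. We set
\[
\nu:=\frac{2^{n-1}\sigma_{2X}-\sigma_X}{2^{n-1}-1},\qquad
f_X:=\kappa*\kappa*\kappa*\nu.
\]
For $g\in\Gamma$, put $\kappa_g(x):=\sum_{\gamma\in\Lambda}\kappa(g^{-1}\gamma x)$. Unfolding shows that
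\begin{equation}\label{e:kernel}
\sum_{\gamma\in\Lambda\gamma_0}f_X(\gamma)=\langle R(\kappa*\nu)\kappa_{\gamma_0},\kappa_I\rangle,
\qquad
\|\kappa_g\|_2^2\le\sum_{\gamma\in\Gamma}(\kappa*\kappa)(\gamma)\ll1.
\end{equation}
We decompose this inner product by Proposition~\ref{p:spectral}. The constants contribute $1/D$, and $\RR$ contributes $O(X^{-\alpha+\eps})$. The contribution of $\EE$ is
\begin{equation}\label{e:eis}
c_n\int_{\re s=n/2}\hat\kappa(s)^3\hat\nu(s)Z(s)\,|ds|,
\qquad
Z(s):=\sum_\OO\frac{E_\OO(I,s)E_\OO(\gamma_0,n-s)}{w(\OO)}.
\end{equation}
By the Cauchy--Schwarz inequality, Proposition~\ref{p:spectral} (1) and~\eqref{e:kernel}, we also have
\begin{equation}\label{e:bessel}
\int_{\re s=n/2}|\hat\kappa(s)|^2|Z(s)|\,|ds|\ll1.
\end{equation}
We must show that~\eqref{e:eis} is $O(X^{1-n+\eps})$.

\begin{claim}\label{c:pole}
There is a function $V(s)$, independent of $X$, holomorphic for $\re s<n+1$ and of polynomial growth in vertical strips, such that
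\[
\hat\nu(s)=V(s)X^{-s}+O(|s|X^{1-n})\qquad\text{for }\re s=n/2.
\]
\end{claim}

Write a unit vector as $x=(x',x_n)$. With the probability measure on the sphere, we have
\[
\hat\sigma_Y(s)=Y^{-s}\int\left(|x'|^2+Y^{-2n}x_n^2\right)^{-s/2}dx.
\]
Put $\beta:=1/2-1/n$. The integrand differs from $|x'|^{-s}$ by
\[
\ll|s|\,|x'|^{-n/2}\min\left(1,Y^{-2n}|x'|^{-2}\right)
\le|s|\,Y^{-n\beta}|x'|^{-n/2-\beta}.
\]
This is integrable, since $n/2+\beta<n-1$. Hence $\hat\sigma_Y(s)=b(s)Y^{-s}+O(|s|Y^{1-n})$, where the beta integral gives
\[
b(s):=\int|x'|^{-s}dx
=\frac{\Gamma(\frac n2)\,\Gamma(\frac{n-1-s}2)}{\Gamma(\frac{n-1}2)\,\Gamma(\frac{n-s}2)}.
\]
The only pole of $b$ in $\re s<n+1$ is a simple one at $s=n-1$. So the claim holds with $V(s):=b(s)(2^{n-1-s}-1)/(2^{n-1}-1)$.

\medskip

Since $s\hat\kappa(s)$ is bounded on the line of integration, \eqref{e:bessel} shows that the error term in Claim~\ref{c:pole} contributes $O(X^{1-n})$. Put $W:=\hat\kappa^3V$. The theorem is now a consequence of the following.

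\begin{claim}\label{c:shift}
We have $\displaystyle\int_{\re s=n/2}W(s)X^{-s}Z(s)\,ds\ll X^{1-n+\eps}$.
\end{claim}

By~\eqref{e:w}, we can write
\[
Z(s)=\frac JD\,\bE\sum_{r\in\PP}E_r(I,s)E_{r\gamma}(I,n-s).
\]
We remove the primitivity conditions by M\"obius inversion. First,
\[
E_r(I,s)=\sum_{(q,N)=1}\mu(q)q^{-s}\zeta_N(\bar qr,s),
\]
and this series converges absolutely for $\re s>1$ and $s\ne n$. Second, a sum over $\PP$ is the sum over $c\mid N$ of $\mu(c)$ times the sum over the nonzero vectors divisible by $c$. With $M:=N/c$, we have $\zeta_N(cr,s)=c^{-s}\zeta_M(r,s)$. Using Lemma~\ref{l:dyadic}, we obtain on $\re s=n/2$ the absolutely convergent expansion
\[
Z(s)=\frac1D\sum_{\substack{cM=N\\ M\ge2}}\frac{\mu(c)J}{c^n}
\sum_{A,B}\ \sum_{(lq,N)=1}
\frac{\mu(l)\mu(q)}{(lA)^s(qB)^{n-s}}\,T_{A,B}(l\bar q,s).
\]

Fix $M,A,B,l$, and put $Q_0:=XA/B$, so that $1\le Q_0\le X^2$. We integrate term by term. For $q\le Q_0$ we move the contour to $\re s=n-\eps$, and for $q>Q_0$ we move it to $\re s=n-1-\eps$. No pole is crossed, and the rapid decay of $W$ absorbs all powers of $|s|$. Note that
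\[
\left|X^{-s}A^{-s}(qB)^{s-n}\right|=(XA)^{-n}(Q_0/q)^{n-\re s}.
\]
The last factor is at most $Q_0^\eps$ for $q\le Q_0$, and it equals $(Q_0/q)^{1+\eps}$ for $q>Q_0$. We apply Lemma~\ref{l:correlation}, with $\eps/2$ in place of $\eps$, to $Q=2^jQ_0$ for $j\ge0$. The sum over $j$ converges. Since $J/c^n\le M^n$, the terms with the given $M,A,B,l$ contribute
\[
\ll\frac{X^{O(\eps)}}{D\,l^{n/2}}\left(\frac M{XA}\right)^n\left(A^n+\frac{kA^{n-1}BQ_0}M\right)
=\frac{X^{O(\eps)}}{D\,l^{n/2}}\left(\frac{M^n}{X^n}+\frac{kM^{n-1}}{X^{n-1}}\right).
\]
As $M\le N\le X$, $k\ge1/2$ and $kN^{n-1}=D$, this is $\ll l^{-n/2}X^{1-n+O(\eps)}$. The sum over $l$ converges, and there are $O(N^\eps)$ triples $(M,A,B)$. After renaming $\eps$, we obtain Claim~\ref{c:shift}.
\end{proof}

\begin{proof}[Completing the proof of Theorem~\ref{t:main}]
We prove the theorem for all $n\ge3$ with the exponent $1/\alpha$, which also covers Remark~\ref{r:three}. We may assume that $D\ge2$. Let $X:=C_1D^{1/\alpha+\eps}$, where $C_1$ is a large constant. Then $X\ge N$ by Lemma~\ref{l:level}. Applying Theorem~\ref{t:count} with a sufficiently small value of $\eps$, we can make its error term at most $1/(5D)$. The sum of $f_X$ over each coset is then nonzero, and so $\rep(\Lambda)\ll X$.

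Let $\Lambda'$ be generated by the elements of $\Lambda$ in the support of $f_X$, together with the generators of $\Gamma(N)$ from Lemma~\ref{l:principal}. All of these have norm $O(X)$. Since $\Gamma(N)\le\Lambda'\le\Lambda$, the group $\Lambda'$ has level $N$, and Theorem~\ref{t:count} applies to it with the same error term. The sums of $f_X$ over $\Lambda$ and over $\Lambda'$ coincide. Therefore
\[
\frac1D-\frac1{D\,[\Lambda:\Lambda']}\le\frac2{5D},
\]
which forces $\Lambda'=\Lambda$.

Finally, start from the generators of $\Gamma(N)$, and add one of the other generators only when it enlarges the group. Each addition at least doubles the image in $\bar\Gamma$. So there are $O(\log N)=O(\log D)$ additions.
\end{proof}

\begin{rem}\label{r:gap}
The norm of $R(\sigma_X)$ on $\EE$ has the exact order $X^{-n/2}$, by the formula for $\hat\sigma_X$ above. If we bound~\eqref{e:eis} by this norm, the same argument gives only the exponent $2/n$ in Theorem~\ref{t:main}.
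\end{rem}

\section{Optimality of the upper bound}\label{s:optimal}

The extremal examples come from the higher rank analogue of $\Gamma_0(p)$. Let $p\equiv1\pmod4$ be a prime. We let $\Gamma_0(p)\le\SL(n,\bZ)$ consist of the matrices whose last row is congruent to $(0,\dots,0,a)$ modulo $p$ for some $a$. Let $\Lambda_p$ be its subgroup of index two on which $a$ is a square. Then
\[
[\Gamma:\Lambda_p]=2\,\frac{p^n-1}{p-1}<3p^{n-1}.
\]

\begin{lem}\label{l:lower}
For all $n\ge3$, we have $\gen(\Lambda_p)\ge p$ and $\rep(\Lambda_p)\ge p$.
\end{lem}

\begin{proof}
Let $\gamma\in\Gamma_0(p)$ have norm less than $p$. The first $n-1$ entries of its last row are multiples of $p$, so they vanish. Hence the last row is $(0,\dots,0,\pm1)$. The matrices with such a last row form a group that does not contain $I+pE_{n1}\in\Lambda_p$. This gives the first inequality.

Since $-1$ is a square modulo $p$, we also have $\gamma\in\Lambda_p$. So the coset $\Gamma_0(p)\setminus\Lambda_p$ contains no matrix of norm less than $p$.
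\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:optimal}]
For all large $D$, there is a prime $p\equiv1\pmod4$ such that
\[
\tfrac12(D/3)^{1/(n-1)}\le p\le(D/3)^{1/(n-1)}.
\]
Then $[\Gamma:\Lambda_p]\le D$, and Lemma~\ref{l:lower} shows that both maxima are $\gg D^{1/(n-1)}$. Theorem~\ref{t:main} gives the matching upper bounds.
\end{proof}

\end{document}
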